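\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lt}{lt}
\newcommand{\JEP}{\mathrm{JEP}}
\newcommand{\WAP}{\mathrm{WAP}}
\newcommand{\fra}{Fra\"{\i}ss\'{e} }
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\title[Weak amalgamation and word maps]{Weak amalgamation, word maps and large conjugacy classes in Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{weak amalgamation, ample generics, word maps, pro-$p$ topology}
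\subjclass[2020]{03E15, 54H11, 20E05}

\begin{document}

\begin{abstract}
By a theorem of Malicki, a Polish group $G$ of permutations of a countable structure has a generic $n$-tuple iff $n$-tuples of $G$-extendable partial bijections have the joint embedding property and the weak amalgamation property. We determine all tuples of words that, in every Polish group, send generic tuples to generic tuples. They are the bases of those subgroups of the free group that are closed in the pro-$p$ topology for every prime $p$. Every other tuple of words has nowhere dense image in one fixed non-archimedean group with ample generics. We also find the exact dimensions in which joint embedding and weak amalgamation have to be assumed. In particular, a dense $3$-diagonal conjugacy class yields dense classes in all dimensions, while a dense $2$-diagonal conjugacy class does not.
\end{abstract}

\maketitle

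\section{Introduction}

A group $G$ acts on each of its powers $G^n$ by
\[ g\cdot(\Phi_1,\ldots,\Phi_n)=(g\Phi_1g^{-1},\ldots,g\Phi_ng^{-1}), \]
and the orbits of this action are the \emph{$n$-diagonal conjugacy classes}. If $G$ is Polish, a tuple is called \emph{generic} when its class is comeager, and \emph{locally generic} when its class is non-meager. The group has \emph{ample generics} if it has generic tuples of every length. Every tuple $w=(w_1,\ldots,w_k)$ of elements of the free group $F_n$ defines an equivariant \emph{word map} $w:G^n\to G^k$. So one generic tuple $\Phi$ gives many diagonal conjugacy classes, those of the tuples $w(\Phi)$, and one can ask which of them must be large.

For non-archimedean groups, generic tuples are governed by the joint embedding property JEP and the weak amalgamation property WAP. Extending work of Ivanov \cite{Iv}, and of Kechris and Rosendal \cite{KeRo}, Malicki \cite{Ma} proved the following for every countable structure $M$ and closed $G\leq\Sym(M)$. There is a generic $n$-tuple in $G$ exactly when the family $\KK_{G,n}$ of $n$-tuples of $G$-extendable partial bijections has JEP and WAP, and there is a dense $n$-diagonal class exactly when $\KK_{G,n}$ has JEP. A topological form of this criterion, due to Rosendal (see \cite{BMT}), applies to all Polish groups. These results concern one class in one dimension. Many groups have a generic element but no generic pair (see \cite{Tr2,KwMa,KRS,BKKM}), and Kwiatkowska and Malicki \cite{KwMa} asked whether the higher dimensions behave like the higher orders of weak mixing.

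We strengthen the conclusion of Malicki's theorem as far as word maps allow. Call a tuple $w$ in $F_n$ \emph{admissible} if it is a basis of the subgroup $H$ that it generates, and every finitely generated $K$ with $H\lneq K\leq F_n$ has a non-zero homomorphism to $\ZZ$ vanishing on $H$. Equivalently (Proposition \ref{pr:Prop}), $w$ is a basis of a subgroup that is closed in the pro-$p$ topology of $F_n$ for every prime $p$. In Theorems \ref{th:Words} and \ref{th:Main}, we show that JEP and WAP for $\KK_{G,n}$ are equivalent to the existence of $\Phi\in G^n$ such that $w(\Phi)$ is generic for \emph{every} admissible $w$. The proof works in all Polish groups, and for locally generic tuples too. Since $F_2$ contains admissible tuples of every length, a special case is that generic pairs give ample generics.

Next, we prove that no further tuple of words can be added. Using ultrametric spaces, we construct a non-archimedean group $G_*$ with ample generics in which every non-admissible word map has nowhere dense image. This gives the characterization in Theorem \ref{th:Char}. For a single word $w\neq 1$ it says the following: if $w$ is not a proper power, its values are comeager in every Polish group with a generic pair, and otherwise they are nowhere dense in $G_*$. The closest earlier results that we know of concern particular groups. Words that are not proper powers are surjective on infinite symmetric groups (Lyndon \cite{Ly}, Mycielski \cite{My}), and the generic isometry of the rational Urysohn space is conjugate to its non-zero powers (Rosendal \cite{Ro}). The group $G_*$ shows that the latter property does not follow from ample generics.

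Finally, we turn to the hypotheses. Theorem \ref{th:Dim} lists all pairs $(j,m)$ for which JEP for $\KK_{G,j}$ and WAP for $\KK_{G,m}$ imply that there is a comeager, or a dense, $n$-diagonal conjugacy class. For dense classes the analogy with weak mixing fails: JEP for triples implies JEP in all dimensions, but JEP for pairs does not.

\section{Definitions}

Let $M$ be a countable structure, and let $G\leq\Sym(M)$ be closed. By $\KK_{G,n}$ we denote the family of all $n$-tuples $S$ of bijections between finite subsets of $M$ that extend to elements of $G$. We write $[S]$ for the set of tuples in $G^n$ extending $S$. These sets form a base of $G^n$. (In \cite{Ma}, the domains are finitely generated substructures. This does not affect JEP and WAP if $M$ is locally finite or $G\leq\Aut(M)$. In general, finite domains are needed to make $[S]$ open.) An embedding of $S$ into $T$ is given by $g\in G$ with $gS_ig^{-1}\subseteq T_i$ for $i\leq n$. The family has JEP if any two of its elements embed into a third one. It has WAP if every $S$ has an extension $T$ such that any two extensions of $T$ can be amalgamated over $S$. In terms of the sets $[S]$, these properties read as follows.

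\begin{itemize}
\item $\JEP_n$: for all non-empty open $O_1,O_2\subseteq G^n$, we have $G\cdot O_1\cap O_2\neq\emptyset$.
\item $\WAP_n$: for every non-empty open $O\subseteq G^n$, and every neighborhood $V$ of $1$ in $G$, there is a non-empty open $O'\subseteq O$ such that $V\cdot O_1\cap O_2\neq\emptyset$ for all non-empty open $O_1,O_2\subseteq O'$.
\end{itemize}

We use these two conditions for arbitrary Polish groups. They are vacuous for $n=0$, and they pass from $n$ to smaller numbers because coordinate projections are continuous, open and equivariant.

A \emph{Polish $G$-space} is a Polish space with a continuous action of a Polish group $G$. Its point is \emph{generic} (\emph{locally generic}) if the orbit of this point is comeager (non-meager). The next two statements are known. The first is a form of Effros' theorem, and the second is the criterion from \cite{Iv,KeRo,Ma,BMT}. We include the short proofs.

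\begin{lemma}\label{le:Effros}
Let $x$ be a point of a Polish $G$-space, and let $V$ range over open neighborhoods of $1$ in $G$.
\begin{enumerate}
\item If every $V\cdot x$ is somewhere dense, then $x$ is locally generic.
\item If $x$ is locally generic, then for every $V$ there is an open $N\ni x$ such that $V\cdot x$ is comeager in $N$, and $N\cap G\cdot x\subseteq V\cdot x$.
\item If $x$ is locally generic and has a dense orbit, then $x$ is generic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $G\cdot x$ is covered by countably many closed nowhere dense sets $D_i$. By the Baire theorem, one of the sets $\{g:g\cdot x\in D_i\}$ contains some $gV$. Then $V\cdot x$ is nowhere dense.

(2) Take an open $W\ni 1$ with $W^{-1}W\subseteq V$. The set $W\cdot x$ is analytic, and countably many of its translates cover $G\cdot x$, so it is comeager in some non-empty open set. This open set contains a point $u\cdot x$ with $u\in W$. Translating by $u^{-1}$, we see that $V\cdot x$ is comeager in a neighborhood of $x$. As $V$ was arbitrary, there is an open $N\ni x$ in which $W\cdot x$ is comeager. If $y\in N\cap G\cdot x$, then $W\cdot y$ is comeager near $y$, so it meets $W\cdot x$, and $y\in V\cdot x$.

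(3) By (2), the orbit is comeager in an open set containing it.
\end{proof}

\begin{proposition}\label{pr:Crit}
A Polish group $G$ has a dense $n$-diagonal conjugacy class iff it satisfies $\JEP_n$, and then comeager many $n$-tuples have a dense class. It has a generic $n$-tuple iff it satisfies $\JEP_n$ and $\WAP_n$.
\end{proposition}

\begin{proof}
The first statement follows from the Baire theorem. Suppose that there is a comeager class, and fix $O$ and $V$. Take a generic $\Phi\in O$, and an open $W\ni1$ with $WW^{-1}\subseteq V$. Any open neighborhood $O'\subseteq O$ of $\Phi$ in which $W\cdot\Phi$ is dense witnesses $\WAP_n$.

Conversely, let $O'$ be as in $\WAP_n$ for a given $V$. For every non-empty open $O_2\subseteq O'$, the open set $V^{-1}\cdot O_2$ is dense in $O'$. Hence $V\cdot\Phi$ is dense in $O'$ for comeager many $\Phi\in O'$. The union of such sets $O'$ is dense in $G^n$. Letting $V$ run over a countable base at $1$, we get from Lemma \ref{le:Effros}(1) that comeager many tuples are locally generic. Under $\JEP_n$, one of them has a dense class, and so it is generic.
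\end{proof}

We write $\rk K$ for the rank of a free group $K$. For graphs and immersions we refer to \cite{St}, and for Bass--Serre theory and the Kurosh subgroup theorem, to \cite{Se}.

\section{Words and generic tuples}

The proof of the main result has a topological part and an algebraic part. In the topological part, a long tuple is recovered from a short one together with an element that shifts it, much as in the embedding theorem of Higman, Neumann and Neumann \cite{HNN}. For a Polish $G$-space $X$, let $G$ act diagonally on $X^m$, and on $G\times X$ by $g\cdot(t,x)=(gtg^{-1},g\cdot x)$. The mappings
\[ \pi_m:G\times X\to X^m,\qquad \pi_m(t,x)=(x,t\cdot x,\ldots,t^{m-1}\cdot x), \]
are continuous and equivariant.

\begin{lemma}\label{le:Shift}
If $(t,x)$ is (locally) generic, then so is $\pi_m(t,x)$, for every $m\geq1$.
\end{lemma}

\begin{proof}
We use induction on $m$. The mapping $\pi_1$ is a projection, so it sends non-meager sets to non-meager sets, and dense sets to dense sets. In view of Lemma \ref{le:Effros}(3), this settles the case $m=1$.

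Suppose that $(t,x)$ and $z=\pi_m(t,x)$ are locally generic, and fix an open $V\ni1$. By Lemma \ref{le:Effros}(2), there are open sets $W\ni 1$ and $O\ni x$ with
\[ WtW^{-1}\times O\subseteq\overline{V\cdot(t,x)}. \]
By the same lemma, there are open sets $N\ni z$ and $N'\ni t\cdot z$ such that $W\cdot z$ is comeager in $N$, and $Wt\cdot z$ is comeager in $N'$. The set
\[ P=\{(y_0,\ldots,y_m): y_0\in O,\ (y_0,\ldots,y_{m-1})\in N,\ (y_1,\ldots,y_m)\in N'\} \]
is an open neighborhood of $\pi_{m+1}(t,x)$. Preimages of meager sets under projections are meager, so for comeager many $y\in P$ there are $u,v\in W$ with
\[ (y_0,\ldots,y_{m-1})=u\cdot z,\qquad (y_1,\ldots,y_m)=vt\cdot z. \]
For such $y$, put $s=vtu^{-1}$. Then $s\cdot y_i=y_{i+1}$ for all $i<m$, that is, $y=\pi_{m+1}(s,y_0)$. Since $(s,y_0)\in\overline{V\cdot(t,x)}$, we get $y\in\overline{V\cdot\pi_{m+1}(t,x)}$. Thus $V\cdot\pi_{m+1}(t,x)$ is dense in $P$, and $\pi_{m+1}(t,x)$ is locally generic by Lemma \ref{le:Effros}(1).

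If $(t,x)$ and $z$ are generic, the same argument applies with $V=W=G$, $O=X$ and $N=N'=X^m$. It shows that the orbit of $\pi_{m+1}(t,x)$ is also dense.
\end{proof}

The algebraic part is a tower of infinite cyclic covers. This technique goes back to Magnus and Papakyriakopoulos, and we use it in the form introduced by Howie \cite{How}.

\begin{lemma}\label{le:Tower}
Let $\GG$ be a family of finitely generated subgroups of $F_n$ such that $F_n\in\GG$, and
\begin{enumerate}
\item[(a)] free factors of elements of $\GG$ are in $\GG$,
\item[(b)] if $t,x_1,\ldots,x_r$ is a basis of $K\in\GG$, and $m\geq 0$, then the group
\[ K_m=\langle t^ix_jt^{-i}: |i|\leq m,\ 1\leq j\leq r\rangle \]
is in $\GG$.
\end{enumerate}
Then $\GG$ contains every subgroup generated by an admissible tuple.
\end{lemma}

\begin{proof}
First, let $K\in\GG$, let $\phi:K\to\ZZ$ be an epimorphism, and let $L$ be a finitely generated free factor of $\ker\phi$. We claim that $L\in\GG$. Carrying out the Euclidean algorithm by Nielsen moves, we find a basis $t,x_1,\ldots,x_r$ of $K$ with $\phi(t)=1$ and all $\phi(x_j)=0$. Then $\ker\phi=\bigcup_mK_m$, so $L\leq K_m$ for some $m$. By the Kurosh theorem, $L$ is a free factor of $K_m$, and the claim follows from (a) and (b).

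Now let $w=(w_1,\ldots,w_k)$ be admissible, and let $H$ be the group it generates. Let $R$ be the rose with $\pi_1(R)=F_n$, let $Y$ be a wedge of $k$ subdivided circles, and let $f_0:Y\to R$ be the graph map that reads $w_i$ along the $i$-th circle. Consider all factorizations $Y\to Z\to R$ of $f_0$ into maps of based graphs such that $f:Y\to Z$ is onto, $Z\to R$ is an immersion, and $\pi_1(Z)$, regarded as a subgroup of $F_n$, is in $\GG$. By (a), $Z=f_0[Y]$ gives one. As $Y$ is finite, we can choose a factorization in which $Z$ has the largest possible number of vertices. Put $K=\pi_1(Z)$, so that $H\leq K$.

Suppose that $H\neq K$. By admissibility, there is an epimorphism $\phi:K\to\ZZ$ vanishing on $H$. Therefore $f$ lifts to the cover of $Z$ corresponding to $\ker\phi$. Let $Z'$ be the image of the lift. It is a finite connected subgraph of the cover, so $\pi_1(Z')$ is a finitely generated free factor of $\ker\phi$, and it is in $\GG$. The covering map restricts to an immersion of $Z'$ onto $Z$. By maximality, this immersion is injective on vertices, and hence it is an isomorphism. But then $K\leq\ker\phi$, a contradiction. Thus $H=K\in\GG$.
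\end{proof}

\begin{theorem}\label{th:Words}
Let $G$ be a Polish group, and let $w$ be an admissible tuple in $F_n$. If $\Phi\in G^n$ is (locally) generic, then so is $w(\Phi)$.
\end{theorem}

\begin{proof}
Let $\GG$ consist of all finitely generated $K\leq F_n$ with a basis $u$ such that $u(\Phi)$ is (locally) generic; the trivial group is included. The choice of $u$ does not matter, because a change of basis induces an equivariant homeomorphism of $G^{\rk K}$. We have $F_n\in\GG$. Condition (a) of Lemma \ref{le:Tower} holds because subtuples of (locally) generic tuples are (locally) generic.

To verify (b), apply Lemma \ref{le:Shift} to the $G$-space $X=G^r$ and to the point $(t(\Phi),(x_1(\Phi),\ldots,x_r(\Phi)))$. It follows that the words $t^ix_jt^{-i}$, where $0\leq i\leq 2m$ and $1\leq j\leq r$, send $\Phi$ to a (locally) generic tuple. Conjugating this tuple by $t(\Phi)^{-m}$ does not change its class, and gives the value at $\Phi$ of a basis of $K_m$. So $K_m\in\GG$, and Lemma \ref{le:Tower} applies.
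\end{proof}

Admissibility can be stated in more familiar terms. Recall that the \emph{pro-$p$ topology} of a group has normal subgroups of $p$-power index as a base at the identity.

\begin{proposition}\label{pr:Prop}
A basis of a non-trivial finitely generated $H\leq F_n$ is admissible iff $H$ is closed in the pro-$p$ topology of $F_n$ for every prime $p$.
\end{proposition}

\begin{proof}
We use the following standard fact (see \cite[Section 1]{MSW}). If $L$ is a free factor of a finitely generated free group $K$, or a normal subgroup of $p$-power index, then $L$ is closed in the pro-$p$ topology of $K$, and this topology induces the pro-$p$ topology of $L$.

Fix $p$, and let $\GG$ consist of the finitely generated subgroups of $F_n$ that are closed, and inherit their own pro-$p$ topology from $F_n$. Then (a) of Lemma \ref{le:Tower} holds. So does (b): if $p^e>2m$, then, by the Schreier method, $K_m$ is a free factor of the kernel of the homomorphism $K\to\ZZ/p^e$ given by $t\mapsto1$, $x_j\mapsto0$. Hence admissible tuples generate closed subgroups.

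Conversely, suppose that $K\gneq H$ is finitely generated, and has no non-zero homomorphism to $\ZZ$ vanishing on $H$. Then $K/H[K,K]$ is finite. Let $p$ be a prime not dividing its order. Every proper subgroup of a finite $p$-group lies in a normal subgroup of index $p$, so $H$ and $K$ have the same image under every homomorphism from $F_n$ to a finite $p$-group. Thus $K$ is contained in the closure of $H$.
\end{proof}

For example, a single word $w\neq1$ is admissible iff it is not a proper power, since a free group of rank at least $2$ has a non-zero homomorphism to $\ZZ$ killing any given element. In $F_2=\langle x,y\rangle$, the tuples $(x,yxy^{-1},\ldots,y^kxy^{-k})$ are admissible, as they generate free factors of normal subgroups of $p$-power index for every $p$. On the other hand, the pair $(x,yxyx^{-1}y^{-1})$ is not admissible: it generates a proper subgroup that maps onto the abelianization of $F_2$.

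\begin{theorem}\label{th:Main}
Let $M$ be a countable structure, let $G\leq\Sym(M)$ be closed, and let $n\geq1$. The following are equivalent:
\begin{enumerate}
\item $\KK_{G,n}$ has JEP and WAP,
\item there is a generic $n$-tuple in $G$,
\item there is $\Phi\in G^n$ such that, for every $k$ and every admissible $k$-tuple $w$ in $F_n$, the $k$-diagonal conjugacy class of $w(\Phi)$ is comeager.
\end{enumerate}
For $n\geq 2$, they are also equivalent to ample generics. The same is true for every Polish group $G$, with (1) read as $\JEP_n$ and $\WAP_n$.
\end{theorem}

\begin{proof}
Proposition \ref{pr:Crit} gives (1)$\Leftrightarrow$(2), and Theorem \ref{th:Words} gives (2)$\Rightarrow$(3). A basis of $F_n$ is admissible, so (3)$\Rightarrow$(2). If $n\geq2$, then (2) gives a generic pair, and $F_2$ contains admissible tuples of every length.
\end{proof}

\begin{corollary}
Let $G$ be a Polish group with a generic pair, and let $w\neq 1$ be a word, in any number of variables, that is not a proper power. Then every generic element of $G$ is a value of $w$, and every element of $G$ is a product of two values of $w$.
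\end{corollary}

\begin{proof}
By Theorem \ref{th:Main}, some value of $w$ lies in the comeager conjugacy class $D$, and so all elements of $D$ are values of $w$. For every $g\in G$, the comeager sets $D$ and $gD^{-1}$ intersect.
\end{proof}

\section{Ultrametric spaces}

In this section, we prove the converse of Theorem \ref{th:Words}. The groups that we use are built from completions of Hall's wreath powers \cite{Ha} of a cyclic group of prime order. We obtain ample generics by extending partial automorphisms and amalgamating total ones, a method from \cite{HHLS} that was applied to full isometry groups of ultrametric spaces in \cite{Ma2}.

Fix a prime $p$. Let $U$ be the vector space over $\ZZ/p$ with basis $\{e_r:r\in\QQ^{>0}\}$, and for $S\subseteq\QQ^{>0}$, let $U_S$ be the span of $\{e_r:r\in S\}$. For $z=\sum_r z_re_r\neq0$, let $|z|$ be the largest $r$ with $z_r\neq0$, and let $\lt(z)=z_{|z|}e_{|z|}$ be the leading term of $z$. Set $|0|=0$, $\lt(0)=0$, and
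\[ d(x,y)=|y-x|,\qquad \ell(x,y)=\lt(y-x). \]
Then $d$ is an ultrametric on $U$, and it is determined by $\ell$. Comparing leading terms, we get for all $a,x,y\in U$:
\begin{gather}
\text{if } a\neq x, \text{ then } \ell(a,x)=\ell(a,y) \iff d(x,y)<d(a,x), \label{eq:1}\\
\text{if } \ell(a,x)\neq\ell(a,y), \text{ then } \ell(x,y)=\lt(\ell(a,y)-\ell(a,x)). \label{eq:2}
\end{gather}
By an \emph{isomorphism} between subsets of $U$, we mean a bijection preserving $\ell$.

\begin{lemma}\label{le:Homog}
For every $S\subseteq\QQ^{>0}$, every isomorphism $f$ between finite subsets of $U_S$ extends to an automorphism of $U_S$.
\end{lemma}

\begin{proof}
By back and forth, it suffices to extend a non-empty $f$ to one new point $x\in U_S$. Let $a\in\dom(f)$ be nearest to $x$, and put $x'=f(a)+\ell(a,x)$. Then $x'\in U_S$, and $\ell(f(a),x')=\ell(a,x)$. For $b\in\dom(f)$, the choice of $a$ and \eqref{eq:1} give $\ell(a,b)\neq\ell(a,x)$. Now \eqref{eq:2} gives $\ell(f(b),x')=\ell(b,x)$, so we can send $x$ to $x'$.
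\end{proof}

\begin{lemma}\label{le:Amalg}
Let $A\subseteq B\subseteq U$ be finite, with $A$ possibly empty. There is an isomorphism $\iota:B\to B'\subseteq U$ such that $\iota$ is the identity on $A$, $B\cap B'=A$, and the following holds. If $g,h$ are automorphisms of $B$ that preserve $A$ and agree on $A$, then $g\cup\iota h\iota^{-1}$ is an automorphism of $B\cup B'$.
\end{lemma}

\begin{proof}
Fix a finite non-empty $T$ with $B\subseteq U_T$. If $A=\emptyset$, take $r>\max T$, and put $\iota(y)=y+e_r$. This works because $\ell(x,\iota(y))=e_r$ for all $x,y\in B$.

Let $A\neq\emptyset$. Fix a rational $\epsilon>0$ smaller than all gaps between distinct elements of $T\cup\{0\}$. For $y\in B\setminus A$, put $r(y)=\min_{a\in A}d(a,y)\in T$ and
\[ \iota(y)=y+e_{r(y)-\epsilon}, \]
and let $\iota$ be the identity on $A$. Since $r(y)-\epsilon\notin T$, we have $B\cap\iota[B]=A$. By \eqref{eq:1}, $\ell(a,\iota(y))=\ell(a,y)$ for all $a\in A$, $y\in B$. For $x,y\in B$, there are three cases.

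Case 1: $\ell(a,x)\neq\ell(a,y)$ for some $a\in A$. By \eqref{eq:2}, each of $\ell(x,y)$, $\ell(\iota(x),\iota(y))$ and $\ell(x,\iota(y))$ is equal to $\lt(\ell(a,y)-\ell(a,x))$.

Case 2: $x=y\in A$. Then these three values are $0$.

Case 3: neither of the above holds. Then $x,y\notin A$, and $r(x)=r(y)>d(x,y)$ by \eqref{eq:1}. So $\iota$ translates $x$ and $y$ by the same vector, and $\ell(\iota(x),\iota(y))=\ell(x,y)$. Also $d(x,y)<r(x)-\epsilon$, and so $\ell(x,\iota(y))=e_{r(x)-\epsilon}$.

It follows that $\iota$ is an isomorphism, and that $\ell(x,\iota(y))$ depends only on the set $\{(\ell(a,x),\ell(a,y)):a\in A\}$. This set does not change when $(x,y)$ is replaced by $(g(x),h(y))$. Hence $g\cup\iota h\iota^{-1}$ preserves $\ell$.
\end{proof}

Let $C$ be the free group with basis $c_1,c_2,\ldots$. For $A\subseteq U$, by an \emph{automorphism of $A\times C$} we mean a mapping
\[ (x,c)\mapsto(g(x),\lambda(x)c), \]
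where $g$ is an automorphism of $A$, and $\lambda:A\to C$ is any function. Let $G_p$ be the group of all automorphisms of $U\times C$. It is closed in $\Sym(U\times C)$, and it acts on $U$ through the first coordinate. Put
\[ G_*=\prod_{p\text{ prime}}G_p. \]
This is a closed group of permutations of the disjoint union of the underlying sets.

\begin{proposition}\label{pr:Ample}
The groups $G_p$ and $G_*$ have ample generics.
\end{proposition}

\begin{proof}
Let $\bar a$ be an $n$-tuple of automorphisms of $A\times C$, where $A$ is finite. The set $[\bar a]$ of its extensions in $G_p^n$ is non-empty by Lemma \ref{le:Homog}. It is open, because an automorphism is determined on $A\times C$ by its values on $A\times\{1\}$. Moreover, a given non-empty open subset of $G_p^n$ contains such a set $[\bar a]$ with $A=U_S$, for every sufficiently large finite $S$. Indeed, a basic open set prescribes finitely many values. These lie in $U_S\times C$ once $S$ is large, and Lemma \ref{le:Homog} applies to the finite set $U_S$.

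To prove $\WAP_n$, fix $O$ and $V$. Choose $A$ and $\bar a$ as above so that $O'=[\bar a]\subseteq O$, and $V$ contains the pointwise stabilizer of $A\times C$. Let $O_1,O_2\subseteq O'$ be non-empty and open. There are a finite $B\supseteq A$, and tuples $\bar h,\bar g$ of automorphisms of $B\times C$, with $[\bar h]\subseteq O_1$ and $[\bar g]\subseteq O_2$. Both tuples extend $\bar a$. Take $\iota:B\to B'$ from Lemma \ref{le:Amalg}, and $v\in G_p$ such that $v(y,c)=(\iota(y),c)$ for $y\in B$. Then $v\in V$, and each $f_i=g_i\cup vh_iv^{-1}$ is an automorphism of $(B\cup B')\times C$. The non-empty set $[\bar f]$ is contained in $v\cdot O_1\cap O_2$.

The same argument with $A=\emptyset$ proves $\JEP_n$. By Proposition \ref{pr:Crit}, $G_p$ has ample generics. The product over $p$ of the comeager classes in $G_p^n$ is a comeager class in $G_*^n$.
\end{proof}

\begin{lemma}\label{le:Fix}
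Let $K$ be a finitely generated group acting on $U$ by automorphisms, and let $H\leq K$ be such that no non-zero homomorphism $K\to\ZZ/p$ vanishes on $H$. If $H$ fixes $0$, then so does $K$.
\end{lemma}

\begin{proof}
Let $r$ be the maximum of $d(0,g(0))$ over a finite set of generators $g$ of $K$, and suppose that $r>0$. Every generator preserves the ball $B=\{x:|x|\leq r\}$, and hence so does $K$. For $x,y\in B$, the difference $y_r-x_r$ is the coefficient of $e_r$ in $\ell(x,y)$, so it is preserved by $K$. Therefore $g\mapsto g(0)_r$ is a homomorphism $K\to\ZZ/p$. It vanishes on $H$, and it is non-zero on some generator, a contradiction.
\end{proof}

\begin{theorem}\label{th:Char}
Let $n,k\geq1$, and let $w$ be a $k$-tuple in $F_n$. The following are equivalent:
\begin{enumerate}
\item $w$ is admissible,
\item $w$ is a basis of a subgroup that is closed in the pro-$p$ topology of $F_n$ for every prime $p$,
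\item in every Polish group, $w$ sends locally generic tuples to locally generic tuples,
\item in every Polish group, $w$ sends generic tuples to generic tuples,
\item the image of $w:G_*^n\to G_*^k$ is somewhere dense.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{pr:Prop}, (1) and (2) are equivalent, and by Theorem \ref{th:Words}, they imply (3) and (4). Each of (3) and (4) implies (5), because $G_*$ has a generic $n$-tuple.

Suppose that $w$ is not admissible, and let $H$ be the group it generates. Then there is a finitely generated $K$ such that $H\leq K\leq F_n$, the group $K/H[K,K]$ is finite, and $w$ is not a basis of $K$. (If $w$ is not a basis of $H$, take $K=H$.) Note that $\rk K\leq k$. Fix a prime $p$ not dividing the order of $K/H[K,K]$, and consider the non-empty open set
\[ O=\{\Psi\in G_p^k:\Psi_i(0,1)=(0,c_i)\text{ for } i\leq k\}. \]

Assume that $w(\Phi)\in O$ for some $\Phi\in G_p^n$, and let $F_n$ act on $U\times C$ and on $U$ through $\Phi$. Then $H$ fixes $0\in U$, and by Lemma \ref{le:Fix}, so does $K$. Hence the formula $g(0,c)=(0,\theta(g)c)$ defines a homomorphism $\theta:K\to C$ with $\theta(w_i)=c_i$. Composing $\theta$ with the retraction of $C$ onto $\langle c_1,\ldots,c_k\rangle$, we get an epimorphism from a free group of rank at most $k$ onto a free group of rank $k$. Such an epimorphism is an isomorphism, as finitely generated free groups are Hopfian. So $w$ is a basis of $K$, a contradiction.

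Thus $w[G_p^n]$ misses $O$. Being invariant, it misses $G_p\cdot O$, which is open, and dense by $\JEP_k$. So $w[G_p^n]$ is nowhere dense. The same is then true of its preimage under the projection $G_*^k\to G_p^k$, which contains $w[G_*^n]$. Therefore (5) fails.
\end{proof}

\begin{corollary}
There is a non-archimedean Polish group with ample generics in which, for every $m\geq2$, the set of $m$-th powers is nowhere dense.
\end{corollary}

\section{Joint embedding and dense conjugacy classes}

In this section, we find the dimensions in which JEP and WAP have to be assumed. Lemma \ref{le:Shift} uses exact conjugacy, and dense classes provide only approximate conjugacy. As a result, one more dimension is needed for them.

\begin{theorem}\label{th:Dense}
Let $G$ be a Polish group that satisfies $\JEP_3$, or both $\JEP_2$ and $\WAP_1$. Then $G$ has a dense $n$-diagonal conjugacy class for every $n$.
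\end{theorem}

\begin{proof}
A word map with dense image sends dense classes to dense classes. Assume $\JEP_3$. By $\JEP_2$, the word map
\[ (x,y,s)\mapsto(x,y,sxs^{-1},sys^{-1}) \]
has dense image in $G^4$. Taking its product with the identity on $G^{n-3}$, we see that $\JEP_n$ implies $\JEP_{n+1}$ for every $n\geq3$.

Now assume $\JEP_2$ and $\WAP_1$. It suffices to show that $(x,s)\mapsto(x,s\cdot x,s^2\cdot x)$ has dense image in $G^3$, as this gives $\JEP_3$. Fix non-empty open $O_0,O_1,O_2\subseteq G$. By Proposition \ref{pr:Crit}, there is a pair $(x,y)\in O_0\times O_1$ with a dense class such that $x$ and $y$ are generic elements of $G$. Fix $z\in O_2$, and $s_i\in G$ with $s_i\cdot(x,y)\to(y,z)$. The elements $s_i\cdot x$ lie in the class of $y$, so Lemma \ref{le:Effros}(2) gives $v_i\to1$ with $v_is_i\cdot x=y$. For large $i$, the element $s=v_is_i$ satisfies $s\cdot x=y\in O_1$ and $s^2\cdot x=s\cdot y\in O_2$.
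\end{proof}

\subsection{An example with JEP for pairs but not for triples}

The group will be obtained by iterating the following extension. Let $\Gamma$ be a finitely generated free group, let $E$ be free on $a,b$, and put
\[ \Gamma'=\Gamma*E*\langle s\rangle,\qquad E'=sEs^{-1},\qquad L=\langle\Gamma,E,E'\rangle=\Gamma*E*E'. \]
Thus $\Gamma'$ is the HNN extension of $L$ with associated subgroups $E$ and $E'$. Below, `$2$-generated' means generated by at most two elements.

\begin{lemma}\label{le:HNN}
In this situation:
\begin{enumerate}
\item if $g\in\Gamma'\setminus L$, then $L\cap gLg^{-1}$ is contained in a $2$-generated subgroup of $L$,
\item if $K\leq\Gamma'$ is $2$-generated, then so is $K\cap L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Bass--Serre tree of the HNN extension has a vertex $o$ with stabilizer $L$, and the edges at $o$ form the $L$-set $L/E\sqcup L/E'$. In (1), the group $L\cap gLg^{-1}$ fixes the distinct vertices $o$ and $g(o)$. So it fixes an edge at $o$, and lies in an $L$-conjugate of $E$ or $E'$.

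For (2), take the union of all $K$-translates of the segments joining $o$ to its images under the generators of $K$. This is a $K$-invariant subtree with finite quotient. Hence $K$ is the fundamental group of a finite graph of groups, with vertex groups $K_v$ and edge groups $K_e$, where $K_o=K\cap L$. All these groups are finitely generated by Howson's theorem, being intersections of two finitely generated subgroups of the free group $\Gamma'$.

Apply the Kurosh theorem to $K_v$, as a subgroup of a conjugate of $\Gamma*E*E'$. It gives a free product decomposition of $K_v$ whose factors include an edge stabilizer from each $K_v$-orbit of edges at the corresponding vertex of the tree. Therefore
\[ \rk K_v=f_v+\sum_{e\text{ at }v}\rk K_e \]
for some $f_v\geq0$, where loops are counted twice. Let $\beta$ be the first Betti number of the underlying graph. Additivity of the Euler characteristic gives
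\[ 2\geq\rk K=\beta+\sum_v\rk K_v-\sum_e\rk K_e=\beta+\sum_vf_v+\sum_e\rk K_e. \]
If there is no loop at $o$, then $\rk K_o\leq f_o+\sum_e\rk K_e\leq2$. Otherwise $\beta\geq1$, and $\rk K_o\leq2(f_o+\sum_e\rk K_e)\leq2$.
\end{proof}

\begin{proposition}\label{pr:Pairs}
There is a closed group of permutations of a countable set that has a dense $2$-diagonal conjugacy class but no dense $3$-diagonal conjugacy class.
\end{proposition}

\begin{proof}
We construct finitely generated free groups $\Gamma_0\leq\Gamma_1\leq\ldots$ acting compatibly on countable sets $X_0\subseteq X_1\subseteq\ldots$. Let $\Gamma_0=F_3$ act on $X_0=F_3$ by left translations, let $x_0=1$, and let $x_1,x_2,x_3$ be the basis of $F_3$. Call a subgroup of $\Gamma_i$ \emph{connecting} if $x_0,x_1,x_2,x_3$ lie in one of its orbits. We maintain two conditions, which clearly hold for $i=0$:
\begin{enumerate}
\item[(I)] no $2$-generated subgroup of $\Gamma_i$ is connecting,
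\item[(II)] no stabilizer in $\Gamma_i$ of a point of $X_i$ is connecting.
\end{enumerate}

At stage $i$, we are given a quadruple $(g,h,g',h')$ in $\Gamma=\Gamma_i$. Let $\Gamma_{i+1}=\Gamma'$ be as above, and let $\rho:L\to\Gamma_i$ be the retraction with
\[ \rho(a)=g,\quad\rho(b)=h,\quad\rho(sas^{-1})=g',\quad\rho(sbs^{-1})=h'. \]
Let $L$ act on $X_i$ through $\rho$, and let $X_{i+1}=\Gamma_{i+1}\times_LX_i$ be the induced $\Gamma_{i+1}$-set. It is the disjoint union of the translates $\gamma X_i$, where $\gamma L\in\Gamma_{i+1}/L$. In particular, an element of $\Gamma_{i+1}$ sending a point of $X_i$ into $X_i$ belongs to $L$. So if $K\leq\Gamma_{i+1}$ is connecting, then so is $\rho[K\cap L]$.

Now (I) for $i+1$ follows from (I) for $i$ and Lemma \ref{le:HNN}(2). To check (II), let $K$ be the stabilizer of $z\in X_{i+1}$. If $z\in X_i$, then $\rho[K\cap L]$ fixes $z$, so it is not connecting by (II) for $i$. If $z\in\gamma X_i$ with $\gamma\notin L$, then $K\leq\gamma L\gamma^{-1}$. By Lemma \ref{le:HNN}(1), $\rho[K\cap L]$ lies in a $2$-generated subgroup of $\Gamma_i$, so it is not connecting by (I) for $i$.

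We arrange the construction so that every quadruple in $\Gamma_\infty=\bigcup_i\Gamma_i$ is treated at infinitely many stages. Let $X=\bigcup_iX_i$, and let $G$ be the closure of the image of $\Gamma_\infty$ in $\Sym(X)$.

Let $O_1,O_2\subseteq G^2$ be non-empty and open. There are $g,h,g',h'\in\Gamma_\infty$, and a finite $A\subseteq X$, such that $O_1$ contains all pairs agreeing with $(g,h)$ on $A$, and $O_2$ contains all pairs agreeing with $(g',h')$ on $A$. This quadruple is treated at some stage $i$ with $A\subseteq X_i$. The elements added at that stage satisfy $(a,b)\in O_1$ and $s\cdot(a,b)\in O_2$. Thus $\JEP_2$ holds.

Finally, consider the non-empty open set of all $\Phi\in G^3$ with $\Phi_j(x_0)=x_j$ for $j=1,2,3$. No such $\Phi$ has a common fixed point $z$. Otherwise we could approximate it on $\{x_0,z\}$ by a triple in some $\Gamma_i$ with $z\in X_i$, contradicting (II). So no such $\Phi$ is conjugate into the non-empty open set of triples fixing $x_0$, and $\JEP_3$ fails.
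\end{proof}

\subsection{An example with WAP but without JEP for pairs}

Let $\Omega=\{1,\ldots,6\}$, and
\[ \Lambda=\{1,(12)(34),(12)(56),(34)(56)\}\leq\Sym(\Omega). \]
Every element of $\Lambda$ has a fixed point, but $\Lambda$ has no common fixed point. Let $\CC$ be the class of triples $(X,Y,c)$, where $X,Y$ are finite, possibly empty, sets, and $c:X\times Y\to\Omega$. An embedding into $(X',Y',c')$ is a triple $(\sigma,\tau,\lambda)$, where $\sigma:X\to X'$ and $\tau:Y\to Y'$ are injections, $\lambda\in\Lambda^X$, and
\[ c'(\sigma x,\tau y)=\lambda_xc(x,y)\quad\text{for all } x\in X,\ y\in Y. \]
These are embeddings of first-order structures. The universe is $(X\times\Lambda)\sqcup Y$, with a predicate for $Y$. For each $\nu\in\Lambda$ there is a unary function sending $(x,\mu)$ to $(x,\mu\nu)$ and fixing $Y$. For each $\omega\in\Omega$ there is a binary relation that holds of $(x,\mu)$ and $y$ iff $c(x,y)=\mu\omega$. Missing values of $c$ can be filled in arbitrarily, so $\CC$ is a \fra class.

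The next proof uses valuation functions, in the manner of \cite{HKN}.

\begin{lemma}\label{le:EPPA}
Every $A\in\CC$ embeds into some $B\in\CC$ such that every isomorphism between substructures of $A$ extends to an automorphism of $B$.
\end{lemma}

\begin{proof}
For $A=(X,Y,c)$, put
\[ B=(X\times\Sym(\Omega)^Y,\ Y\times\Omega^X,\ c_B),\qquad c_B((x,\alpha),(y,\beta))=\alpha(y)(\beta(x)). \]
Embed $A$ by $x\mapsto(x,1)$ and $y\mapsto(y,c(\cdot,y))$, with trivial $\lambda$. Let $(\sigma,\tau,\lambda)$ be an isomorphism from the substructure on $X_0\subseteq X$, $Y_0\subseteq Y$ to another substructure of $A$. Extend $\sigma$ and $\tau$ to permutations of $X$ and $Y$, and extend $\lambda$ to $X$ arbitrarily. For $(x,y)\in X\times Y$, choose $\gamma_{xy}\in\Sym(\Omega)$ so that
\[ \gamma_{xy}=\lambda_x\ \text{ if } x\in X_0,\qquad \gamma_{xy}c(x,y)=c(\sigma x,\tau y)\ \text{ if } y\in Y_0. \]
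The two requirements are compatible on $X_0\times Y_0$. Send $(x,\alpha)$ to $(\sigma x,\alpha')$, and $(y,\beta)$ to $(\tau y,\beta')$, where
\[ \alpha'(\tau y')=\lambda_x\alpha(y')\gamma_{xy'}^{-1}\quad(y'\in Y),\qquad\beta'(\sigma x')=\gamma_{x'y}\beta(x')\quad(x'\in X). \]
Together with the function $(x,\alpha)\mapsto\lambda_x$, this is an automorphism of $B$. By the choice of $\gamma_{xy}$, it extends the given isomorphism.
\end{proof}

\begin{proposition}\label{pr:NoJEP}
Let $M$ be the \fra limit of $\CC$. The group $G=\Aut(M)$ satisfies $\JEP_1$, and $\WAP_n$ for every $n$, but it does not satisfy $\JEP_2$.
\end{proposition}

\begin{proof}
By Lemma \ref{le:EPPA}, tuples of automorphisms of finite substructures of $M$ are cofinal in $\KK_{G,n}$. As $M$ is ultrahomogeneous, we can therefore work with actions of $F_n$ on elements of $\CC$, and with equivariant embeddings.

For $\JEP_1$, take automorphisms of two disjoint elements of $\CC$. Let $X,Y$ be the unions of the corresponding sets, and let $g=(\sigma,\tau,\lambda)$ be the union of the automorphisms. We need to extend $c$ to $X\times Y$ so that its graph is invariant under $g(x,y,\omega)=(\sigma x,\tau y,\lambda_x\omega)$. Suppose that $c(x,y)$ is undefined, and let $m$ be the length of the orbit of $(x,y)$. Then $g^m$ acts on $\{(x,y)\}\times\Omega$ as an element of $\Lambda$, so it fixes some $(x,y,\omega)$. The orbit of this triple defines $c$ on the orbit of $(x,y)$.

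For $\WAP_n$, let $F_n$ act on $A=(X,Y,c)$. An automorphism $g=(\sigma,\tau,\lambda)$ acts on $\Omega^X$ by $(g\beta)(\sigma x)=\lambda_x\beta(x)$. So the action of $F_n$ extends to the structure
\[ A^+=(X,Y\sqcup\Omega^X,c^+),\qquad\text{where } c^+\supseteq c\text{ and }c^+(x,\beta)=\beta(x). \]
Let $B_i=(X_i,Y_i,c_i)$, $i=1,2$, be equivariant extensions of $A^+$ that intersect in $A^+$. For $y\in Y_i$, let $y^*\in\Omega^X$ be the restriction of $c_i(\cdot,y)$ to $X$. This is a point of $A^+$, and $y\mapsto y^*$ is equivariant. To a pair $(x,y)$ with $x\in X_1\setminus X$ and $y\in Y_2\setminus Y_1$, assign the value $c_1(x,y^*)$, and do the same with the indices $1,2$ exchanged. This makes $B_1\cup B_2$ an equivariant amalgam over $A^+$.

Finally, write $M=(X_M,Y_M,c)$. The pairs in $G^2$ that fix some $x\in X_M$, and whose two elements $\lambda_x$ generate $\Lambda$, form a non-empty, open and invariant set. So do the pairs that fix some $y\in Y_M$. These sets are disjoint, since otherwise $c(x,y)$ would be a common fixed point of $\Lambda$. Thus $\JEP_2$ fails.
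\end{proof}

\begin{theorem}\label{th:Dim}
Let $j,m\geq0$. The following holds in the class of all Polish groups, and also in the class of closed groups of permutations of countable structures.
\begin{enumerate}
\item For $n\geq2$, the conjunction of $\JEP_j$ and $\WAP_m$ implies the existence of a comeager $n$-diagonal conjugacy class if and only if $j\geq2$ and $m\geq2$.
\item For $n\geq3$, it implies the existence of a dense $n$-diagonal conjugacy class if and only if $j\geq3$, or $j=2$ and $m\geq1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications hold in the listed cases by Theorems \ref{th:Main} and \ref{th:Dense}. For $j\leq1$, both fail by Proposition \ref{pr:NoJEP}. For $j=2$ and $m=0$, the second one fails by Proposition \ref{pr:Pairs}. It remains to refute the first one for $m\leq1$. The group $\Aut(\QQ,<)$ satisfies $\JEP_j$ for all $j$, as one tuple of partial automorphisms can be placed to the left of another. It has a generic element by a theorem of Truss \cite{Tr1}, and no generic pair by a theorem of Hodkinson (see \cite{Tr2}).
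\end{proof}

By Proposition \ref{pr:Pairs}, the admissible tuple $(x,yxy^{-1},y^2xy^{-2})$ need not send dense classes to dense classes. So Theorem \ref{th:Char} does not carry over to dense classes, and we leave the following open.

\smallskip
\textbf{Question:} Which tuples of words send dense diagonal conjugacy classes to dense diagonal conjugacy classes in every Polish group?

\end{document}
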